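\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\title[Widely degenerate orthotropic equations]{Global solutions and continuity of the flux for widely degenerate orthotropic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the widely degenerate orthotropic equation of congested traffic, whose flux has components $(|u_{x_i}|-\delta_i)_+^{p_i-1}\sgn u_{x_i}$ with $p_i>2$, and its parabolic version. We classify the Lipschitz global solutions, and prove in every dimension that the flux of a bounded solution is continuous. In particular, the optimal flow in the model of Brasco and Carlier is continuous. The results hold for an arbitrary finite network of directions.
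\end{abstract}

\keywords{Widely degenerate equations, orthotropic diffusion, congested traffic, Lipschitz global solutions.}
\subjclass[2020]{35B65, 35J70, 35K65, 35B53, 49N60.}

\maketitle

\section{Introduction and main result}

This paper is about the regularity of the flux in the equation
\begin{equation}\label{model}
u_t=\sum_{i=1}^n\partial_{x_i}\Big(\big(|u_{x_i}|-\delta_i\big)_+^{p_i-1}\sgn u_{x_i}\Big)+f,
\end{equation}
where the thresholds $\delta_i\ge0$ and the exponents $p_i>2$ are given, and $f$ is bounded. Stationary solutions are included throughout. We treat \eqref{model} as a special case of
\begin{equation}\label{general}
u_t=\sum_{i=1}^N\partial_{v_i}\big(g_i(\partial_{v_i}u)\big)+f
\end{equation}
in an open subset of $\R^n\times\R$. Here $v_1,\dots,v_N$ are constant vectors that span $\R^n$, and $g_i\in C^1(\R)$.

The following terminology will be used.
\begin{itemize}
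\item A continuous function $a:\R\to[0,\infty)$ is \textit{admissible} if, for some $b\in\R$, it is nonincreasing on $(-\infty,b]$ and nondecreasing on $[b,\infty)$. We always assume that the coefficients $a_i:=g_i'$ are admissible. They may vanish on an interval or on a half-line.
\item The coefficients have \textit{power growth} if there are $p_i>2$ such that
\begin{equation}\label{growth}
\lim_{|\tau|\to\infty}|\tau|^{2-p_i}a_i(\tau)\in(0,\infty)\qquad\text{for every } i.
\end{equation}
\item The functions $g_i(\partial_{v_i}u)$ are the components of the \textit{flux}.
\item A \textit{Lipschitz solution} is a distributional solution with $u,\nabla u\in L^\infty_{\rm loc}$. Under \eqref{growth}, a \textit{bounded weak solution} is a distributional solution with $u\in L^\infty_{\rm loc}$ and $\partial_{v_i}u\in L^{p_i}_{\rm loc}$.
\item A \textit{Lipschitz global solution} is a Lipschitz solution in $\R^n\times(-\infty,0)$ with $f=0$ and globally bounded $\nabla u$.
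\end{itemize}

The stationary equation comes from the continuum limit of Wardrop equilibria on a dense grid of streets \cite{BaC,BC1}. For $p_i=p$ and $q=p/(p-1)$, the equilibrium traffic in a domain $\Omega$ solves
\begin{equation}\label{beckmann}
\min\Big\{\sum_{i=1}^n\int_\Omega\frac{|\Gamma_i|^q}{q}+\delta_i|\Gamma_i|\,dx\ :\ -\operatorname{div}\Gamma=f\text{ in }\Omega,\quad \Gamma\cdot\nu=0\text{ on }\partial\Omega\Big\}.
\end{equation}
By duality, the minimizer is the flux of a stationary solution of \eqref{model}. The threshold $\delta_i$ is the cost of travelling along an empty street, so it is positive in this model. More general networks lead to \eqref{general}; see \cite{Ha}.

In the isotropic model of \cite{BCS} the flux is $(|\nabla u|-1)_+^{p-1}\nabla u/|\nabla u|$. Its continuity was proved by Santambrogio and Vespri \cite{SV} in the plane and by Colombo and Figalli \cite{CF} in every dimension. The parabolic case is treated in \cite{BDGP}. These results use that the equation is elliptic as soon as the gradient leaves a bounded convex set.

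For the orthotropic model, the theory in higher dimensions has concentrated on bounds for the gradient. Brasco and Carlier \cite{BC2} proved local integrability to every finite power. Lipschitz continuity was obtained by Bousquet, Brasco and Julin \cite{BBJ} for $n=2$ or $p\ge4$, and by Bousquet, Brasco, Leone and Verde \cite{BBLV1} for all $n$ and $p\ge2$. For Lipschitz bounds without thresholds, see also \cite{De}, the paper \cite{BB2} on different exponents, and \cite{BBLV2} on the parabolic equation.

More is known about stationary solutions in the plane. Without thresholds the gradient is continuous \cite{BB1,LR}, and even H\"older continuous \cite{P1,P2}. Planar results on the continuity of the flux for more degenerate equations are in \cite{Ll}. With positive thresholds, we know of no continuity result for the flux when $n\ge3$, nor for time-dependent solutions when $n\ge2$.

The obstacle is that \eqref{model} degenerates on the union of the slabs $\{|\xi_i|\le\delta_i\}$, whose convex hull is the whole gradient space. Convexity of the energy alone is not enough, as Mooney's example in $\R^4$ shows \cite{Mo}. Moreover, the derivatives of a solution obey no Harnack inequality and no strong maximum principle. For instance,
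\begin{equation}\label{shear}
u(x)=x_1\psi(x_2),\qquad \psi>\delta_1,\quad |\psi'|\le\delta_2,
\end{equation}
solves \eqref{model} with $f=0$ in $\{|x_1|<1\}$, and $u_{x_1}=\psi(x_2)$ can have an interior maximum.

\subsection{Main results}

We begin with the global solutions.

\begin{theorem}[Classification of Lipschitz global solutions]\label{T1}
Let $u$ be a Lipschitz global solution of \eqref{general}. Then $u$ does not depend on $t$, and every $g_i(\partial_{v_i}u)$ is constant. In particular, the Lipschitz global solutions of \eqref{model} are exactly the functions
\[
u=\sum_{i\in I}q_ix_i+V\big((x_j)_{j\notin I}\big),
\]
where $I\subset\{1,\dots,n\}$, $|q_i|>\delta_i$ for $i\in I$, and $|V_{x_j}|\le\delta_j$ for $j\notin I$.
\end{theorem}

The local form of this rigidity is the main result of the paper.

\begin{theorem}[Continuity of the flux]\label{T2}
Let $f\in L^\infty_{\rm loc}$. Assume that either
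\begin{enumerate}[label=(\alph*)]
\item $u$ is a Lipschitz solution of \eqref{general}, or
\item \eqref{growth} holds and $u$ is a bounded weak solution of \eqref{general}.
\end{enumerate}
Then $\nabla u$ is locally bounded, and every $g_i(\partial_{v_i}u)$ agrees almost everywhere with a continuous function of $(x,t)$.
\end{theorem}

Case (b) covers \eqref{model} with no restriction on the dimension, the thresholds, or the ratios of the exponents.

\begin{corollary}[Continuity of the optimal traffic]\label{C1}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain, let $1<q<2$, and let $f\in L^\infty(\Omega)$ have mean zero. Then the minimizer of \eqref{beckmann} is continuous in $\Omega$.
\end{corollary}

For positive thresholds $\nabla u$ itself need not be continuous, and by \eqref{shear} the flux need not be $C^1$ even where it is nonzero. Our proof gives no explicit modulus of continuity. It does not cover $p_i<2$, or $p_i=2$ with $\delta_i>0$, because $a_i$ is then not continuous.

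The strategy is the one by which De Silva and Savin \cite{DS}, and then Bayrami and Fotouhi \cite{BF}, classified Lipschitz global solutions of two-phase problems without a monotonicity formula. One looks at points where the slope is almost maximal. A dichotomy then carries the extremal behavior outward to all larger scales, since otherwise the slope at the center would drop by a definite amount.

In \cite{DS,BF} the dichotomy comes from linearizing around a two-plane solution, and the linearized problem is uniformly elliptic. This fails here. We obtain the dichotomy instead from a differential inequality for the slope along chords, in which the length of the chord is a new diffusing variable.

Several other ingredients have earlier sources. The doubling of variables is that of Ishii and Lions \cite{IL}, applied to orthotropic equations in \cite{De}. The directions used in it imitate coupling by reflection \cite{LRo}. Measuring slopes through the Hopf--Lax formula is borrowed from the theory of absolute minimizers \cite{ACJS}, and so is the rigidity produced by a line of maximal slope \cite{CEG}. The Ishii--Lions method was used to pass from flatness to closeness of the gradient in \cite{GJS}.

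\subsection{Notation}\label{notation}

We first make two reductions. If $u$ solves \eqref{general}, then $u(\sum_iy_iv_i,t)$ solves the equation in $\R^N$ with the same $g_i$ and with the coordinate directions. To see this, integrate a test function along the fibers of the linear surjection $y\mapsto\sum_iy_iv_i$. The hypotheses of the two theorems pass to the lifted function, and the conclusions pass back. Next, subtracting a linear function from $u$ translates the argument of each $g_i$. Hence we assume from now on that
\begin{equation}\label{eq}
u_t=\sum_{i=1}^n\partial_i\big(g_i(u_i)\big)+f,
\end{equation}
and that each $a_i$ is admissible with $b=0$.

\begin{description}[style=nextline,leftmargin=2.8cm,font=\normalfont]
\item[$u_i$, $u_{ii}$] partial derivatives in the direction $\ee_i$
\item[$Q_r$] the cylinder $B_r\times(-r^2,0]$
\item[$\cA$] the class of functions that are admissible with $b=0$
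\item[$\sigma_i$] the function $\sqrt{a_i}$
\item[$L$] a bound for all the $|u_i|$
\item[$A$] a bound on $[-L,L]$ for all the coefficients in question
\item[$\Phi^*$] the convex conjugate of $\Phi$
\item[$o_k(1)$] a quantity that tends to zero uniformly as $k\to\infty$
\end{description}

A \textit{classical solution} with coefficients $\tilde a_i$ is a function, $C^2$ in $x$ and $C^1$ in $t$, that satisfies $u_t=\sum_i\tilde a_i(u_i)u_{ii}+f$, where the $\tilde a_i\in\cA$ are \textit{positive}.

\begin{definition}
A \textit{blow-up sequence} consists of classical solutions $u^k$ in $Q_{R_k}$, $R_k\to\infty$, with coefficients $a_i^k$ and right-hand sides $f^k$, such that
\begin{enumerate}[label=(\roman*)]
\item $u^k(0,0)=0$, $|u^k_i|\le L$ and $\|f^k\|_\infty\to0$;
\item $a_i^k\to a_i$ locally uniformly, where the $a_i\in\cA$ satisfy \eqref{growth};
\item $u^k$ converges locally uniformly in $\R^n\times(-\infty,0]$ to a function $U$.
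\end{enumerate}
\end{definition}

By Lemma \ref{compact}, conditions (i) and (ii) imply (iii) for a subsequence, and $U$ is a Lipschitz global solution.

\subsection{Outline of the paper}
Section \ref{sec2} introduces the two-point inequality, and uses it to bound the gradient of solutions that are flat in one direction. Section \ref{sec3} proves the dichotomy for the maximal slope. Theorems \ref{T1} and \ref{T2} and Corollary \ref{C1} are proved in Section \ref{sec4}. The Appendix contains a compactness lemma and the approximation by classical solutions.

\section{From flatness to gradient bounds}\label{sec2}

The aim of this section is to show that a one-sided bound for a derivative of the limit $U$ is inherited by the sequence. The equation need only be nondegenerate in that one direction, and at that one slope.

\begin{proposition}[Flatness controls the gradient]\label{flat}
Let $u^k$ be a blow-up sequence with limit $U$, and let $a_i(\lambda)>0$ for some $i$ and some $\lambda\in\R$. If $U_i\le\lambda$ almost everywhere, then
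\[
\limsup_{k\to\infty}\ \sup_{Q_1}u_i^k\le\lambda.
\]
Likewise, if $U_i\ge\lambda$ almost everywhere, then $\liminf_k\inf_{Q_1}u_i^k\ge\lambda$.
\end{proposition}

After an anisotropic rescaling, this contains the Lipschitz estimate.

\begin{corollary}\label{lip}
Let $a_i\in\cA$ satisfy \eqref{growth}, and let $N_0>0$. There is $L$ with the following property. If $u$ is a classical solution in $Q_3$ with $|u|,|f|\le N_0$, whose coefficients satisfy $|\tilde a_i-a_i|\le1$ on $\R$, then $|u_i|\le L$ in $Q_2$.
\end{corollary}

\begin{proof}
Put $p=\max_ip_i$. Suppose that, along a sequence of such solutions, $E:=\max_i|u_i|^{p_i}$ has $\sup_{Q_2}E\to\infty$. Start at a point $Z\in Q_2$ where $E$ is large. If $E>2E(Z)$ somewhere in $Z+Q_{E(Z)^{-1/(2p)}}$, move to such a point and repeat. The steps decrease geometrically, so the points stay in $Q_{5/2}$, where $E$ is bounded. Thus the process stops. We obtain points $Z=(\bar x,\bar t)$ with $\mu:=E(Z)\to\infty$ and $E\le2\mu$ in $Z+Q_{\mu^{-1/(2p)}}$.

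Set $h=\mu^{1/(4p)}$ and
\[
\hat u(x,t)=\frac1h\Big(u\big((\bar x_i+h\mu^{-1/p_i}x_i)_i,\ \bar t+h^2\mu^{-1}t\big)-u(Z)\Big).
\]
In $Q_h$ we have $|\hat u_i|\le2$ and $|\hat u|\le2N_0/h$, while $\max_i|\hat u_i(0,0)|=1$. The function $\hat u$ is a classical solution with right-hand side bounded by $N_0h/\mu$ and with coefficients
\[
\mu^{-(p_i-2)/p_i}\,\tilde a_i(\mu^{1/p_i}\tau).
\]
These converge locally uniformly to positive multiples of $|\tau|^{p_i-2}$. So we have a blow-up sequence with $U=0$. Proposition \ref{flat} with $\lambda=\pm\frac12$ contradicts $\max_i|\hat u_i(0,0)|=1$.
\end{proof}

\subsection{The comparison functions}\label{comparison}

To $a_i\in\cA$ we associate
\[
\vartheta_i(\tau):=\sgn(\tau)\big(\sigma_i(\tau)-\sigma_i(0)\big)+\int_0^\tau\sigma_i,
\qquad \varphi_i(\tau):=\int_0^\tau\vartheta_i\ \ge0 .
\]
Since $\sigma_i$ is monotone on each side of the origin,
\begin{equation}\label{structure0}
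|\vartheta_i(\tau)|\le(1+|\tau|)\sigma_i(\tau),\qquad
|\sigma_i(\tau)-\sigma_i(\tau')|\le|\vartheta_i(\tau)-\vartheta_i(\tau')| .
\end{equation}
The function $\vartheta_i$ is continuous and nondecreasing, and has the same level sets as $g_i$. Each level set is a point or the interval $\{a_i=0\}$, and $\varphi_i$ vanishes on the latter. If $a_i>0$, or if \eqref{growth} holds, then $\vartheta_i$ maps $\R$ onto $\R$. Along a blow-up sequence, the functions $\vartheta_i^k,\varphi_i^k$ built from $a_i^k$ converge locally uniformly to $\vartheta_i,\varphi_i$. In particular, they are locally equicontinuous.

Now let $\theta_1,\dots,\theta_n$ be any increasing homeomorphisms of $\R$, and put
\[
\Phi(\xi)=\sum_i\Phi_i(\xi_i),\qquad \Phi_i(\tau)=\int_0^\tau\theta_i .
\]
Let $\varpi$ be a nondecreasing modulus of continuity for the $\theta_i$ on $[-L-2,L+2]$, and let $C_0$ bound $n(L+2)|\theta_i|$ on that interval. Then $|\Phi|\le C_0$ on $[-L-2,L+2]^n$.

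Fix $\omega>0$. For $s>0$ we write $r=\omega\sqrt s$, and we only use values of $s$ for which $r\le1$. Define
\[
H(\xi,s):=\frac{s}{(2r)^n}\int_{\xi+[-r,r]^n}\Phi,\qquad
H^*(z,s):=\sup_{\xi\in\R^n}\big(\xi\cdot z-H(\xi,s)\big).
\]
The averaging will compensate for the difference between the gradients at the two ends of a chord. By convexity $H\ge s\Phi$ everywhere. Since linear terms average to zero, we also have
\begin{equation}\label{Hupper}
H(\xi,s)\le s\Phi(\xi)+nsr\varpi(r)\qquad\text{for }\xi\in[-L,L]^n .
\end{equation}

Write $J_i=[\xi_i-r,\xi_i+r]$ and $d_i=\osc_{J_i}\theta_i>0$. The function $H$ is $C^2$, its Hessian in $\xi$ is diagonal, and
\begin{equation}\label{Hs}
H_s=\sum_i\Big(\frac1{4r}\int_{J_i}\Phi_i+\frac{\Phi_i(\xi_i+r)+\Phi_i(\xi_i-r)}4\Big).
\end{equation}
The right-hand side is nondecreasing in $r$, by convexity. Its derivative in $\xi_i$ is an average of values of $\theta_i$ on $J_i$. Therefore
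\[
H_{ss}\ge0,\qquad H_{\xi_is}\in\theta_i(J_i),\qquad H_{\xi_i\xi_i}=\frac{\sqrt s\,d_i}{2\omega}.
\]
It follows that $H^*$ is $C^2$, with $\nabla_zH^*=\xi$ and $H_s^*=-H_s$ when $z=\nabla_\xi H(\xi,s)$. Differentiating once more, the second derivative of $H^*$ in the direction $(\dot z,\dot s)$ is
\begin{equation}\label{hessian}
\sum_i\frac{(\dot z_i-H_{\xi_is}\dot s)^2}{H_{\xi_i\xi_i}}-H_{ss}\dot s^2
\ \le\ \frac{2\omega}{\sqrt s}\sum_i\frac{(\dot z_i-H_{\xi_is}\dot s)^2}{d_i}.
\end{equation}

Given a classical solution $u$ with $|u_i|\le L$, we define its \textit{chord function}
\begin{equation}\label{G}
G(m,s,t):=\max_{|z|_\infty\le3C_0s}\Big[u\big(m+\tfrac z2,t\big)-u\big(m-\tfrac z2,t\big)-H^*(z,s)\Big].
\end{equation}
We use it only for blow-up sequences and on compact sets of $(m,s,t)$, where it is defined for large $k$.

\begin{lemma}\label{chord}
The maximum in \eqref{G} is attained only where $|z|_\infty<3C_0s$, and $|G|\le C_0s$. In particular, $G$ extends continuously by zero to $s=0$. Moreover,
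\begin{equation}\label{slope}
\liminf_{s\to0}\frac{G(m,s,t)}s\ge\Phi\big(\nabla u(m,t)\big).
\end{equation}
\end{lemma}

\begin{proof}
The increment of $u$ in \eqref{G} equals $\xi\cdot z$ for some $\xi\in[-L,L]^n$. Test the supremum defining $H^*$ with $\xi+\sgn(z_i)\ee_i$, where $|z_i|=|z|_\infty$. This shows that the bracket is at most $C_0s-|z|_\infty$.

On the other hand, $H\ge s\Phi$ gives
\begin{equation}\label{young}
H^*(z,s)\le\xi\cdot z-s\Phi(\xi)\qquad\text{whenever }z=s\nabla\Phi(\xi).
\end{equation}
The choice $\xi=0$ yields $G\ge-C_0s$, which proves the first assertions. The choice $\xi=\nabla u(m,t)$ yields \eqref{slope}.
\end{proof}

\subsection{Two-point inequality}

The next lemma says that $G$ is almost a subsolution of an equation whose diffusion in $s$ is nondegenerate.

\begin{lemma}\label{twopoint}
Let $u$ be a classical solution with coefficients $\sigma_i^2$ and with $|u_i|\le L$. Let $P$ be $C^2$ near a point $(m,s,t)$ with $s>0$. Assume that $G-P$ has a local maximum there among times not exceeding $t$, and that $|\nabla_mP|\le2r$ at that point.

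Then there is $\xi\in\R^n$ such that $H_s(\xi,s)=P_s$ and each $J_i$ meets $[-L,L]$. Suppose in addition that, for some $\Lambda\ge1$ and every $i$,
\begin{equation}\label{structure}
|\theta_i|\le\Lambda\sigma_i\quad\text{on }J_i,\qquad \osc_{J_i}\sigma_i\le\Lambda d_i .
\end{equation}
Then, at $(m,s,t)$,
\begin{equation}\label{key}
P_t\le\kappa P_{ss}+\tr(BD_m^2P)+C\varpi(2r)\Big(\frac\omega{\sqrt s}+|\nabla_mP_s|\Big)+2\|f\|_\infty .
\end{equation}
Here $\kappa=2/(n\Lambda^2)$, $C=C(n,\Lambda)$, and $B$ is a symmetric matrix with
\begin{equation}\label{B}
\tfrac12S^2\le B\le2S^2\quad\text{for a diagonal matrix $S$ with }S_{ii}^2\le A.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. Conditions at the maximum.}
Let $z$ realize the maximum in \eqref{G}, and put $x=m+z/2$, $y=m-z/2$ and $\xi=\nabla_zH^*(z,s)$. By Lemma \ref{chord}, the function
\[
u(x,t)-u(y,t)-H^*(x-y,s)-P\big(\tfrac{x+y}2,s,t\big)
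\]
has an unconstrained local maximum in $(x,y,s)$, and a one-sided maximum in $t$. Omitting $t$ from the notation, we get
\[
\nabla u(x)=\xi+\tfrac12\nabla_mP,\quad \nabla u(y)=\xi-\tfrac12\nabla_mP,\quad H_s=P_s,\quad P_t\le u_t(x)-u_t(y).
\]
Thus $u_i(x),u_i(y)\in J_i$. In particular, $J_i\subset[-L-2,L+2]$ and $d_i\le\varpi(2r)$. For every $(\dot x,\dot y,\dot s)$ we also have
\begin{equation}\label{second}
D^2u(x)[\dot x]-D^2u(y)[\dot y]\le D^2H^*[(\dot x-\dot y,\dot s)]+D^2_{m,s}P\big[\big(\tfrac{\dot x+\dot y}2,\dot s\big)\big],
\end{equation}
where square brackets denote the value of a quadratic form.

\medskip
\textbf{Step 2. Choice of directions.}
Let $S_x=\diag(\sigma_i(u_i(x)))$, $S_y=\diag(\sigma_i(u_i(y)))$ and $S=\frac12(S_x+S_y)$. Put
\[
\gamma=\frac1{\Lambda\sqrt{2n}},\qquad \zeta_i=\theta_i(u_i(y)),\qquad e=\gamma S_y^{-1}\zeta .
\]
Then $|e|^2\le\frac12$ by \eqref{structure}. Choose $w^1,\dots,w^n$ with $\sum_lw^l\otimes w^l=\mathrm{Id}-e\otimes e$. We add up \eqref{second} over the $n+1$ directions
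\[
(S_xw^l,S_yw^l,0),\quad l=1,\dots,n,\qquad\text{and}\qquad(S_xe,-S_ye,2\gamma).
\]
By the equation, the left-hand sides add up to
\[
\tr\big(S_x^2D^2u(x)\big)-\tr\big(S_y^2D^2u(y)\big)\ \ge\ P_t-2\|f\|_\infty .
\]

\medskip
\textbf{Step 3. The right-hand sides.}
By \eqref{structure}, $|(S_x-S_y)_{ii}|\le\Lambda d_i$. Write $\dot z=\dot x-\dot y$. In the first $n$ directions, $\dot s=0$ and $|\dot z_i|\le\Lambda d_i$. In the last one,
\[
|\dot z_i-H_{\xi_is}\dot s|=\big|(S_x-S_y)_{ii}e_i+2\gamma(\zeta_i-H_{\xi_is})\big|\le(\Lambda+2\gamma)d_i ,
\]
because $\zeta_i$ and $H_{\xi_is}$ both lie in $\theta_i(J_i)$. By \eqref{hessian}, the terms with $H^*$ add up to at most $C\omega s^{-1/2}\sum_id_i$.

Put $\beta=\frac12(S_x-S_y)e$. The terms with $P$ add up to
\[
\tr(BD_m^2P)+4\gamma\,\beta\cdot\nabla_mP_s+4\gamma^2P_{ss},\qquad B:=S(\mathrm{Id}-e\otimes e)S+\beta\otimes\beta .
\]
Since $|\beta_i|\le S_{ii}|e_i|$, we can write $\beta=Se'$ with $|e'|^2\le\frac12$, and \eqref{B} follows. Finally, $|\beta_i|\le\Lambda d_i$ and $4\gamma^2=\kappa$. This proves \eqref{key}.
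\end{proof}

\subsection{Proof of Proposition \ref{flat}}

By a permutation and a reflection of the variables, it suffices to prove the upper bound for $i=1$.

\medskip
\textbf{Step 1. The barrier.}
Let $\eta\in(0,1)$ be so small that $a_1>0$ on $[\lambda-\eta,\lambda+3\eta]$. Fix $\eps\in(0,1)$ such that $\eps\sum_i\varphi_i^k(\xi_i)\le\eta/2$ on $[-L-2,L+2]^n$ for all $k$. Let $G^k$ be the chord function of $u^k$ associated with
\[
\Phi^k(\xi)=\xi_1+\eps\sum_i\varphi_i^k(\xi_i).
\]
We can choose $C_0$ and $\varpi$ independent of $k$. By \eqref{structure0} and the choice of $\eta$, there is $\Lambda$ such that \eqref{structure} holds for all large $k$, provided that
\begin{equation}\label{range}
J_i\subset[-L-2,L+2]\ \text{ for all }i,\qquad J_1\subset[\lambda-\eta,\lambda+3\eta].
\end{equation}
Let $\iota>0$ be a small constant, to be fixed in Step 3. Take $\omega=\sqrt{\iota(C_0+|\lambda|)}$, and assume $\omega\le\eta/2$. For $(m_0,t_0)\in Q_1$ set
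\[
P=\lambda s+\eta(2s-s^{3/2})+\iota\big(|m-m_0|^2+t_0-t\big)
\]
on $\overline{B_1(m_0)}\times[0,1]\times[t_0-1,t_0]$. We claim that $G^k\le P$ for all large $k$, uniformly in $(m_0,t_0)$. Granting this, \eqref{slope} gives
\[
u_1^k(m_0,t_0)\le\Phi^k\big(\nabla u^k(m_0,t_0)\big)\le\lambda+2\eta ,
\]
and the proposition follows as $\eta\to0$.

\medskip
\textbf{Step 2. Location of a positive maximum.}
Suppose that $G^k-P$ has a positive maximum at $(m,s,t)$. Then $s>0$. Moving along one coordinate at a time, we can write any spatial increment of $U$ as $\xi\cdot z$, with $\xi\in[-L,L]^n$ and $\xi_1\le\lambda$. For such $\xi$,
\[
\xi\cdot z-H^*(z,s)\le H(\xi,s)\le s(\lambda+\eta/2).
\]
Hence $G^k\le s(\lambda+\eta/2)+o_k(1)$. At the maximum point it follows that
\[
\tfrac\eta2s+\iota\big(|m-m_0|^2+t_0-t\big)\le o_k(1).
\]
So $s<1$, $|m-m_0|<1$ and $t>t_0-1$ when $k$ is large. From $G^k\le C_0s$ we also get $\iota|m-m_0|^2\le(C_0+|\lambda|)s$. This says that $|\nabla_mP|\le2r$.

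\medskip
\textbf{Step 3. Contradiction.}
Let $\xi$ be given by Lemma \ref{twopoint}. We have $P_s\in[\lambda+\eta/2,\lambda+2\eta]$, and $0\le H_s-\xi_1\le\eta/2$ by \eqref{Hs}. Thus $\xi_1\in[\lambda,\lambda+2\eta]$, and \eqref{range} holds. Multiplying \eqref{key} by $\sqrt s\le1$, we obtain
\[
\tfrac34\kappa\eta\le(1+4nA)\iota+C\varpi(2)\,\omega+2\|f^k\|_\infty .
\]
Neither $\kappa$ nor $C$ depends on $\iota$ or $k$. The inequality therefore fails if $\iota$ is small and $k$ is large. \qed

\section{Dichotomy for the maximal slope}\label{sec3}

Let $u^k$ be a blow-up sequence with limit $U$. Given weights $c_i>0$, we measure slopes by
\begin{equation}\label{Phi}
\Phi(\xi)=\sum_ic_i\varphi_i(\xi_i).
\end{equation}
This function is convex, $C^1$ and superlinear, so $\Phi^*$ is finite and continuous. Assume that
\begin{equation}\label{M}
\limsup_{k\to\infty}\ \sup_{Q_R}\Phi(\nabla u^k)\le M\qquad\text{for every }R>0 .
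\end{equation}
Averaging $\nabla u^k$ along a segment and passing to the limit, we see that $U(x,t)-U(y,t)=\xi\cdot(x-y)$ for some $\xi\in[-L,L]^n$ with $\Phi(\xi)\le M$. By Young's inequality,
\begin{equation}\label{HL}
U(x,t)-U(y,t)\le s\,\Phi^*\Big(\frac{x-y}s\Big)+sM\qquad\text{for every }s>0 .
\end{equation}
Equality can hold only if
\begin{equation}\label{equality}
x-y=s\nabla\Phi(\xi)\quad\text{for some }\xi\in[-L,L]^n\text{ with }\Phi(\xi)=M .
\end{equation}
The following proposition transfers the maximal slope from the origin to chords of every length.

\begin{proposition}[Nonlinear dichotomy]\label{dichotomy}
Under \eqref{M}, at least one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item There are $r_0,\eps_0>0$ such that $\Phi(\nabla u^k)\le M-\eps_0$ in $Q_{r_0}$ for all large $k$.
\item For every $s>0$ and $t<0$ there is $z\in\R^n$ such that equality holds in \eqref{HL} for $x=z/2$ and $y=-z/2$.
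\end{enumerate}
\end{proposition}

\begin{proof}
Let $G^k$ be the chord function of $u^k$ associated with $\Phi^k=\sum_ic_i\varphi_i^k$ and with a number $\omega$ chosen below. We take $C_0$ and $\varpi$ independent of $k$. By \eqref{structure0}, condition \eqref{structure} holds on all subintervals of $[-L-2,L+2]$, with $\Lambda$ depending only on $L$ and the $c_i$. This fixes $\kappa$.

Suppose that (ii) fails at $(s_0,t_0)$. By continuity and compactness, there are $\eta>0$ and $\rho\in(0,s_0)$ such that
\begin{equation}\label{gap}
U\big(m+\tfrac z2,t_0\big)-U\big(m-\tfrac z2,t_0\big)-s\Phi^*(z/s)\le sM-\eta
\end{equation}
whenever $|m|_\infty\le\rho$, $|s-s_0|\le\rho$ and $|z|_\infty\le3C_0s$. We show that this gap reaches $s=0$ at time $t=0$.

\medskip
\textbf{Step 1. The barrier.}
Put $\alpha=\pi/(2\rho)$ and $\chi(m)=\prod_i\cos^4(\alpha m_i)$. In the open cube $\{|m|_\infty<\rho\}$ write $T_i=\tan(\alpha m_i)$. Then
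\[
D^2\chi=\alpha^2\chi\,\big(16\,T\otimes T-4\diag(1+T_i^2)\big).
\]
For every matrix $B$ satisfying \eqref{B}, it follows that
\begin{equation}\label{cutoff}
\tr(BD^2\chi)\ge\alpha^2\chi\sum_iS_{ii}^2\big(8T_i^2-8(1+T_i^2)\big)\ge-\mu\chi,\qquad\mu:=8nA\alpha^2 .
\end{equation}
No lower bound for $S$ is needed here, because $S$ is diagonal and $\chi$ is a product.

Fix a nonzero $h_0\in C_c^\infty((s_0-\rho,s_0+\rho))$ with $0\le h_0\le1$, and let $h(s,t)$ solve
\[
\begin{cases}
h_t=\kappa h_{ss}-\mu h&\text{in }(0,2s_0)\times(t_0,0],\\
h=0&\text{for }s\in\{0,2s_0\},\\
h=h_0&\text{for }t=t_0 .
\end{cases}
\]
Then $0\le h\le1$, and $h$ is smooth in the closed rectangle, by odd reflection. By the Hopf lemma, $\iota:=\frac14h_s(0,0)>0$. Let
\[
\psi(s)=2s-\frac{s^{3/2}}{\sqrt{2s_0}},\qquad\text{so that}\quad s\le\psi(s)\le2s\ \text{ on }[0,2s_0].
\]
For small $\eps>0$ we define
\[
P(m,s,t)=sM-\eps\chi(m)h(s,t)+\eps\iota\,\psi(s)
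\]
on $\mathcal D=[-\rho,\rho]^n\times[0,2s_0]\times[t_0,0]$. Since $h_s$ is bounded and $h(0,t)=0$, there is $C_1$, independent of $\eps$, such that
\[
|\nabla_mP|\le2C_1\eps\sqrt s,\qquad|\nabla_mP_s|\le C_1\eps/\sqrt s\qquad\text{in }\mathcal D .
\]
We choose $\omega=C_1\eps$. Then $|\nabla_mP|\le2r$ and $r\le C\eps$ in $\mathcal D$. From now on, $C$ denotes constants independent of $\eps$ and $k$.

We claim that, if $\eps$ is small and then $k$ is large,
\begin{equation}\label{claim}
G^k\le P\qquad\text{in }\mathcal D .
\end{equation}

\medskip
\textbf{Step 2. The parabolic boundary.}
The increment of $u^k$ along a chord equals $\xi\cdot z$, where $\xi$ is the average of $\nabla u^k$ on the chord. By \eqref{M} and convexity, $\Phi^k(\xi)\le M+o_k(1)$. Using $\xi\cdot z-H^*\le H(\xi,s)$ and \eqref{Hupper}, we get
\[
G^k\le s\big(M+o_k(1)+C\eps\,\varpi(C\eps)\big)\le s(M+\eps\iota)
\]
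for small $\eps$ and large $k$. So \eqref{claim} holds wherever $\chi h=0$. This covers the parabolic boundary of $\mathcal D$, except for the part where $t=t_0$ and $|s-s_0|<\rho$.

On that part, let $|z|_\infty\le3C_0s$. We have $s\Phi^*(z/s)=\xi\cdot z-s\Phi(\xi)$ for some $\xi$ in a fixed bounded set. Testing $H^*$ with this $\xi$ gives
\[
H^*(z,s)\ge s\Phi^*(z/s)-C\eps-o_k(1).
\]
By \eqref{gap} and the convergence of $u^k$ to $U$,
\[
G^k\le sM-\eta+C\eps+o_k(1)\le sM-\eps\le P .
\]

\medskip
\textbf{Step 3. The interior.}
If \eqref{claim} fails, then $G^k-P$ has a positive maximum away from the parabolic boundary, and Lemma \ref{twopoint} applies there. By \eqref{cutoff} and the equation for $h$,
\[
P_t-\kappa P_{ss}-\tr(BD_m^2P)=\eps h\big(\mu\chi+\tr(BD^2\chi)\big)-\eps\iota\kappa\psi''\ge\frac{3\iota\kappa}{4\sqrt{2s_0}}\,\frac\eps{\sqrt s}.
\]
Inserting this in \eqref{key} and multiplying by $\sqrt s/\eps$, we find
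\[
\frac{3\iota\kappa}{4\sqrt{2s_0}}\le C\varpi(C\eps)+\frac C\eps\|f^k\|_\infty .
\]
This is false for small $\eps$ and large $k$, so \eqref{claim} holds.

\medskip
\textbf{Step 4. Conclusion.}
Divide \eqref{claim} by $s$ and let $s\to0$. By \eqref{slope},
\[
\Phi^k\big(\nabla u^k(m,t)\big)\le M-\eps\chi(m)h_s(0,t)+2\eps\iota .
\]
Since $\chi(0)h_s(0,0)=4\iota$, the right-hand side is at most $M-\eps\iota$ in a cylinder $Q_{r_0}$ independent of $k$. As $\Phi^k\to\Phi$ locally uniformly, (i) holds with $\eps_0=\eps\iota/2$.
\end{proof}

\section{Classification of Lipschitz global solutions}\label{sec4}

We apply the dichotomy at scales where the range of the gradient has stopped shrinking. Alternative (i) is then excluded, and the long extremal chords of alternative (ii) force the flux to be constant.

\begin{lemma}\label{rigid}
Let $u^k$ be a blow-up sequence. Assume that there is a compact set $K$ such that, for every $R>0$, the sets $\nabla u^k(Q_R)$ converge to $K$ in the Hausdorff distance. Then each function $\xi\mapsto g_i(\xi_i)$ is constant on $K$.
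\end{lemma}

\begin{proof}
\textbf{Step 1. Extremal chords of infinite length.}
Fix weights $c_i>0$ and a time $t<0$, which we omit from the notation. Let $\Phi$ be as in \eqref{Phi}, and let $M=\max_K\Phi$. Then \eqref{M} holds and alternative (i) of Proposition \ref{dichotomy} fails. By (ii) and \eqref{equality}, for each $s>0$ there is $\xi_s\in[-L,L]^n$ with $\Phi(\xi_s)=M$ such that $w_s=\nabla\Phi(\xi_s)$ satisfies
\begin{equation}\label{tight}
U\big(\tfrac s2w_s\big)-U\big(-\tfrac s2w_s\big)=s\Phi^*(w_s)+sM .
\end{equation}
Along a sequence $s\to\infty$ we have $\xi_s\to\bar\xi$, with $\Phi(\bar\xi)=M$. Put
\[
E=\{\xi:\nabla\Phi(\xi)=\nabla\Phi(\bar\xi)\}=E_1\times\dots\times E_n,
\]
where $E_i$ is the level set of $\vartheta_i$ through $\bar\xi_i$. This is a compact convex set.

Let $x\in\R^n$. Apply \eqref{HL}, with $s/2$ in place of $s$, to the pairs $(x,-\frac s2w_s)$ and $(\frac s2w_s,0)$. Adding the two inequalities and subtracting \eqref{tight}, we get
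\[
U(x)-U(0)\le\tfrac s2\Big(\Phi^*\big(w_s+\tfrac2sx\big)-\Phi^*(w_s)\Big)\le\xi_s'\cdot x
\]
for any $\xi_s'$ with $\nabla\Phi(\xi_s')=w_s+\frac2sx$. The points $\xi_s'$ are bounded, and their limit points lie in $E$. Hence $U(x)-U(0)\le\max_{\xi\in E}\xi\cdot x$. In the same way, the pairs $(\frac s2w_s,x)$ and $(0,-\frac s2w_s)$ give $U(x)-U(0)\ge\min_{\xi\in E}\xi\cdot x$. Thus
\begin{equation}\label{squeeze}
U(x,t)-U(0,t)\in\{\xi\cdot x:\xi\in E\}\qquad\text{for every }x\in\R^n .
\end{equation}

\medskip
\textbf{Step 2. Varying the weights.}
Set $q_i(t)=U(\ee_i,t)-U(0,t)$. This number does not depend on the weights, and it lies in $E_i$ by \eqref{squeeze}. Since $\varphi_i$ is constant on $E_i$,
\[
\max_{\xi\in K}\sum_ic_i\varphi_i(\xi_i)=\Phi(\bar\xi)=\sum_ic_i\varphi_i(q_i(t)).
\]
The outer terms agree for all positive weights. Letting $c\to\ee_i$, we obtain
\begin{equation}\label{max}
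\max_{\xi\in K}\varphi_i(\xi_i)=\varphi_i(q_i(t))\qquad\text{for all $i$ and all }t<0 .
\end{equation}
Let $I$ be the set of indices for which this number is positive. If $j\notin I$, then $\varphi_j(\xi_j)=0$ on $K$, and hence $g_j(\xi_j)=g_j(0)$ on $K$. It remains to consider $i\in I$.

The function $\varphi_i$ takes each positive value at most twice, and $q_i(t)$ is continuous. So $q_i(t)\equiv q_i$ by \eqref{max}. Since $\varphi_i(q_i)>0$, we have $a_i(q_i)>0$ and $E_i=\{q_i\}$. Write $x=(x',x'')$, where $x'=(x_i)_{i\in I}$, and let $q=(q_i)_{i\in I}$. By \eqref{squeeze} at $x''=0$ and the Lipschitz bound,
\begin{equation}\label{slices}
|U(x',x'',t)-U(0,t)-q\cdot x'|\le\sqrt n\,L|x''| .
\end{equation}

\medskip
\textbf{Step 3. The parallel slices.}
For $j\notin I$ we have $g_j(u_j^k)\to g_j(0)$ locally uniformly, so $g_j(U_j)=g_j(0)$ by Lemma \ref{compact}. The equation for $U$ therefore contains no derivatives in $x''$. For almost every $x''$, the function $w(x',t)=U(x',x'',t)-q\cdot x'$ is then a weak solution of
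\[
w_t=\sum_{i\in I}\partial_i(\bar a_iw_i)\quad\text{in }\R^I\times(-\infty,0),\qquad\bar a_i=\int_0^1a_i(q_i+\tau w_i)\,d\tau .
\]
This equation is uniformly parabolic, because $a_i(q_i)>0$ and $|w_i|\le2L$.

We check that $w$ is bounded. Its mean against a standard mollifier of radius $R$ has time derivative $O(1/R)$, by the equation. By \eqref{slices}, this mean differs from $U(0,t)$ by at most $\sqrt nL|x''|$. Letting $R\to\infty$, we see that $U(0,\cdot)$ is bounded, and hence so is $w$.

A bounded ancient weak solution of a uniformly parabolic equation in divergence form is constant, by Moser's Harnack inequality \cite{Mos}. Thus $U_i=q_i$ for $i\in I$. Both parts of Proposition \ref{flat}, with $\lambda=q_i$, now give $u_i^k\to q_i$ uniformly in $Q_1$. So $\xi_i=q_i$ on $K$.
\end{proof}

\begin{lemma}[Decay of the oscillation of the flux]\label{decay}
Let $a_i\in\cA$ satisfy \eqref{growth}, and let $N_0,\eta>0$. There are $L,\rho>0$ with the following property. If $u$ is a bounded weak solution of \eqref{eq} with $|u|,|f|\le N_0$ in a neighborhood of $\overline{Q_3}$, then $|u_i|\le L$ almost everywhere in $Q_2$, and
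\[
\operatorname*{ess\,osc}_{Q_\rho}g_i(u_i)\le\eta\qquad\text{for every }i .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1. Classical solutions.}
Let $L$ be given by Corollary \ref{lip} for the bound $10N_0$. We claim that there is $\rho\in(0,1)$ such that $\osc_{Q_\rho}g_i(u_i)\le\eta$ for every classical solution in $Q_1$ with
\[
|u_i|\le L,\qquad|f|\le N_0,\qquad|\tilde a_i-a_i|\le\rho\ \text{ on }\R .
\]
Otherwise, for each integer $k\ge2$, split $[-L,L]^n$ into $N_k$ sets of diameter at most $1/k$, and take a counterexample $u$ for $\rho=k^{-2N_k}$. The number of these sets that meet $\nabla u(Q_{k^{-2l}})$ is nonincreasing in $l$ and lies between $1$ and $N_k$. So it is the same for $l$ and $l+1$, for some $0\le l<N_k$. Put $r_k=k^{-2l-1}$ and
\[
u^k(x,t)=\frac{u(r_kx,r_k^2t)-u(0,0)}{r_k}.
\]
Then $\nabla u^k(Q_k)$ and $\nabla u^k(Q_{1/k})$ are at Hausdorff distance at most $1/k$. The right-hand side of the equation for $u^k$ is bounded by $N_0/k$.

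After passing to a subsequence, $u^k$ is a blow-up sequence and $\nabla u^k(Q_1)$ converges to a compact set $K$. Then $\nabla u^k(Q_R)\to K$ for every $R$, and Lemma \ref{rigid} gives $\osc_{Q_1}g_i(u_i^k)\to0$ for all $i$. But $r_k\ge k^{-2N_k}$, so one of these oscillations exceeds $\eta$. This contradiction proves the claim.

\medskip
\textbf{Step 2. Weak solutions.}
Let $v^\eps$ be the classical solutions given by Lemma \ref{approx}. By Corollary \ref{lip}, $|v_i^\eps|\le L$ in $Q_2$. Step 1 applies to $v^\eps$ when $\eps\le\rho$. Both conclusions follow as $\eps\to0$, by the last part of Lemma \ref{approx}.
\end{proof}

For solutions with $|u_i|\le L$, the growth condition is no restriction. Indeed, we may replace $a_i(\tau)$ by
\begin{equation}\label{modify}
a_i\big(\max\{-L,\min\{\tau,L\}\}\big)+(|\tau|-L)_+^2 .
\end{equation}
This function belongs to $\cA$, satisfies \eqref{growth} with $p_i=4$, and equals $a_i$ on $[-L,L]$.

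\begin{proof}[Proof of Theorem \ref{T1}]
We make the reductions of Section \ref{notation} and the replacement \eqref{modify}. Fix $t_0<0$. By \eqref{time}, the solutions
\[
\frac{u(Rx,t_0+R^2t)-u(0,t_0)}R
\]
are bounded near $\overline{Q_3}$ by a constant independent of $R$. Given $\eta>0$, Lemma \ref{decay} shows that $g_i(u_i)$ has essential oscillation at most $\eta$ in $(0,t_0)+Q_{\rho R}$. Let $R\to\infty$, then $\eta\to0$, and then $t_0\to0$. The flux is constant, and the equation gives $u_t=0$.

For \eqref{model}, a nonzero $i$-th component of the flux means that $u_i\equiv q_i$ with $|q_i|>\delta_i$, while a zero component means that $|u_i|\le\delta_i$. This gives the stated form of $u$. Conversely, each function of that form has constant flux and is therefore a solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The statement is local, so \eqref{modify} reduces case (a) to case (b). Fix a compact subset of the domain. For a small fixed $r>0$ and all $(x_0,t_0)$ in that set, the functions $r^{-1}u(x_0+rx,t_0+r^2t)$ satisfy the hypotheses of Lemma \ref{decay} with the same $N_0$. Hence $\nabla u$ is locally bounded. Moreover, the essential oscillation of $g_i(u_i)$ on cylinders of radius $\rho$ tends to zero with $\rho$, locally uniformly in the center. The mollifications of $g_i(u_i)$ therefore converge locally uniformly, and their limit is the required continuous function.
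\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $p=q/(q-1)>2$. By convex duality \cite{BC1}, the minimizer of \eqref{beckmann} is $\Gamma_i=(|u_i|-\delta_i)_+^{p-1}\sgn u_i$, where $u\in W^{1,p}(\Omega)$ minimizes
\[
\int_\Omega\frac1p\sum_i(|u_i|-\delta_i)_+^p-fu\,dx .
\]
This functional has standard $p$-growth and $f$ is bounded, so $u$ is locally bounded \cite[Chapter 7]{Gi}. Thus $u$ is a stationary bounded weak solution of \eqref{model}, and Theorem \ref{T2} applies.
\end{proof}

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{theorem}{0}
\setcounter{equation}{0}

We collect here the two limiting arguments used above. Both rely on the elementary inequality
\begin{equation}\label{coco}
\big(g(\tau)-g(\tau')\big)^2\le A\big(g(\tau)-g(\tau')\big)(\tau-\tau'),\qquad\tau,\tau'\in[-L,L],
\end{equation}
which holds when $0\le g'\le A$ on $[-L,L]$.

\begin{lemma}[Compactness]\label{compact}
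A solution of \eqref{eq} with $|u_i|\le L$ and bounded $f$ has a continuous representative. It satisfies
\begin{equation}\label{time}
|u(x,t)-u(x,t')|\le C(n)Lr+\Big(\frac{C(n)AL}r+\|f\|_\infty\Big)|t-t'|
\end{equation}
whenever $\overline{B_r(x)}\times[t',t]$ lies in its domain. Consequently, a sequence that satisfies (i) and (ii) in the definition of a blow-up sequence has a subsequence that satisfies (iii). For every blow-up sequence, $g_i(u_i^k)\to g_i(U_i)$ in $L^2_{\rm loc}(\R^n\times(-\infty,0))$, and $U$ is a Lipschitz global solution.
\end{lemma}

\begin{proof}
The mean of $u(\cdot,t)$ against a standard mollifier on $B_r(x)$ differs from $u(x,t)$ by at most $CLr$. Since $|g_i(u_i)-g_i(0)|\le AL$, its time derivative is bounded by $CAL/r+\|f\|_\infty$. This proves \eqref{time}, and the Arzel\`a--Ascoli theorem gives the subsequence.

Next, test the difference of the equations for $u^k$ and $u^l$ with $\zeta(u^k-u^l)$, where $\zeta\ge0$ is smooth and compactly supported. The solutions and the coefficients converge locally uniformly, so
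\[
\sum_i\iint\zeta\,\big(g_i(u_i^k)-g_i(u_i^l)\big)(u_i^k-u_i^l)\to0\qquad\text{as }k,l\to\infty .
\]
By \eqref{coco}, $g_i(u_i^k)$ converges in $L^2_{\rm loc}$ to some $\Gamma_i$. Since $u_i^k\rightharpoonup U_i$, monotonicity gives $(\Gamma_i-g_i(\tau))(U_i-\tau)\ge0$ almost everywhere, for every rational $\tau$. Hence $\Gamma_i=g_i(U_i)$, and we can pass to the limit in the equation.
\end{proof}

Stationary solutions are not determined by their boundary values, so we approximate them too by solutions of parabolic problems.

\begin{lemma}[Approximation]\label{approx}
Let $a_i\in\cA$ satisfy \eqref{growth}, and let $u$ be a bounded weak solution of \eqref{eq} with $|u|,|f|\le N_0$ near $\overline{Q_3}$. For small $\eps>0$ there is a classical solution $v^\eps$ in $Q_3$, with coefficients $a_i^\eps$ and right-hand side $f^\eps$, such that
\[
|a_i^\eps-a_i|\le\eps\ \text{ on }\R,\qquad|f^\eps|\le N_0,\qquad|v^\eps|\le10N_0,
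\]
and $v^\eps\to u$ in $L^2(Q_3)$. If $|v_i^\eps|\le L$ in $Q_2$ for all $i$ and all small $\eps$, then $|u_i|\le L$ in $Q_2$, and $g_i(v_i^\eps)\to g_i(u_i)$ locally in $L^2$ in the interior of $Q_2$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Construction.}
Let $u^\eps$, $f^\eps$ and $\Gamma_i^\eps$ be the space-time mollifications of $u$, $f$ and $g_i(u_i)$. Since $a_i$ is continuous and monotone on each side of $0$, there is a smooth positive $a_i^\eps\in\cA$ with $|a_i^\eps-a_i|\le\eps$. Let $g_i^\eps$ be its primitive with $g_i^\eps(0)=g_i(0)$.

Modify $a_i^\eps$ outside $[-T,T]$ so that it is smooth, constant near $\pm\infty$, and at least $c_\eps:=\min_ja_j^\eps(0)$. For such uniformly parabolic coefficients, the Cauchy--Dirichlet problem in $Q_3$ with right-hand side $f^\eps$ and data $u^\eps$ has a solution $v$ that is continuous in $\overline{Q_3}$ and smooth in $Q_3$; see \cite[Chapter V, \S6 and Chapter VI, \S4]{LSU}. The maximum principle gives $|v|\le10N_0$. We now bound $\nabla v$ independently of $T$.

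Fix $x_0\in\partial B_3$. Since $|x-x_0|^2\le2x_0\cdot(x_0-x)$ in $B_3$, the functions
\[
u^\eps(x_0,t)+\nabla u^\eps(x_0,t)\cdot(x-x_0)\pm C_\eps\big(x_0\cdot(x_0-x)+9-|x|^2\big)
\]
lie above and below $u^\eps$ if $C_\eps$ is large. Their spatial Hessians are $\mp2C_\eps\mathrm{Id}$. So they are a supersolution and a subsolution for a choice of $C_\eps$ that depends only on $u^\eps$, $N_0$ and $c_\eps$. Therefore $|v(x,t)-v(x_0,t)|\le C_\eps'|x-x_0|$.

Increase $C'_\eps$ so that it also bounds $|\nabla u^\eps|$. In $(B_3\cap(B_3-y))\times(-9,0]$, the comparison principle gives
\[
v(x+y,t)\le v(x,t)+|y|\big(C_\eps'+(t+9)\|\nabla f^\eps\|_\infty\big).
\]
Thus $\nabla v$ is bounded independently of $T$. For large $T$ the modification has no effect, and we set $v^\eps=v$.

\medskip
\textbf{Step 2. Convergence.}
Let $w=v^\eps-u^\eps$. Since $u_t^\eps=\sum_i\partial_i\Gamma_i^\eps+f^\eps$, testing the equation for $w$ with $w$ gives
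\begin{equation}\label{energy}
\sup_t\int_{B_3}w^2+\sum_i\iint_{Q_3}\big(g_i^\eps(v_i^\eps)-g_i^\eps(u_i^\eps)\big)w_i
\le3\sum_i\big\|\Gamma_i^\eps-g_i^\eps(u_i^\eps)\big\|_{p_i'}\|w_i\|_{p_i}.
\end{equation}
By \eqref{growth}, both $\Gamma_i^\eps$ and $g_i^\eps(u_i^\eps)$ converge to $g_i(u_i)$ in $L^{p_i'}(Q_3)$. Also by \eqref{growth},
\[
\big(g_i^\eps(\tau)-g_i^\eps(\tau')\big)(\tau-\tau')\ge c|\tau-\tau'|^{p_i}-C,
\]
with $c,C>0$ independent of $\eps$. Hence $w_i$ is bounded in $L^{p_i}$, and then the left-hand side of \eqref{energy} tends to zero. In particular, $v^\eps\to u$ in $L^2(Q_3)$.

Suppose that $|v_i^\eps|\le L$ in $Q_2$. Then $|u_i|\le L$ there, and $|u_i^\eps|\le L$ on each compact subset of the interior of $Q_2$ for small $\eps$. On such a set, \eqref{coco} and \eqref{energy} show that $g_i^\eps(v_i^\eps)-g_i^\eps(u_i^\eps)\to0$ in $L^2$. The last assertion follows.
\end{proof}

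\begin{thebibliography}{99}

\bibitem{ACJS} S. N. Armstrong, M. G. Crandall, V. Julin and C. K. Smart, Convexity criteria and uniqueness of absolutely minimizing functions, \textit{Arch. Ration. Mech. Anal.} 200 (2011).

\bibitem{BaC} J.-B. Baillon and G. Carlier, From discrete to continuous Wardrop equilibria, \textit{Netw. Heterog. Media} 7 (2012).

\bibitem{BF} M. Bayrami and M. Fotouhi, Global minimizers of the two-phase Bernoulli problem with the $p$-Laplace operator, arXiv:2306.04656.

\bibitem{BDGP} V. B\"ogelein, F. Duzaar, R. Giova and A. Passarelli di Napoli, Gradient regularity for a class of widely degenerate parabolic systems, \textit{SIAM J. Math. Anal.} 56 (2024).

\bibitem{BB1} P. Bousquet and L. Brasco, $C^1$ regularity of orthotropic $p$-harmonic functions in the plane, \textit{Anal. PDE} 11 (2018).

\bibitem{BB2} P. Bousquet and L. Brasco, Lipschitz regularity for orthotropic functionals with nonstandard growth conditions, \textit{Rev. Mat. Iberoam.} 36 (2020).

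\bibitem{BBJ} P. Bousquet, L. Brasco and V. Julin, Lipschitz regularity for local minimizers of some widely degenerate problems, \textit{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 16 (2016).

\bibitem{BBLV1} P. Bousquet, L. Brasco, C. Leone and A. Verde, On the Lipschitz character of orthotropic $p$-harmonic functions, \textit{Calc. Var. Partial Differential Equations} 57 (2018).

\bibitem{BBLV2} P. Bousquet, L. Brasco, C. Leone and A. Verde, Gradient estimates for an orthotropic nonlinear diffusion equation, \textit{Adv. Calc. Var.} 16 (2023).

\bibitem{BC1} L. Brasco and G. Carlier, Congested traffic equilibria and degenerate anisotropic PDEs, \textit{Dyn. Games Appl.} 3 (2013).

\bibitem{BC2} L. Brasco and G. Carlier, On certain anisotropic elliptic equations arising in congested optimal transport: local gradient bounds, \textit{Adv. Calc. Var.} 7 (2014).

\bibitem{BCS} L. Brasco, G. Carlier and F. Santambrogio, Congested traffic dynamics, weak flows and very degenerate elliptic equations, \textit{J. Math. Pures Appl.} 93 (2010).

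\bibitem{CF} M. Colombo and A. Figalli, Regularity results for very degenerate elliptic equations, \textit{J. Math. Pures Appl.} 101 (2014).

\bibitem{CEG} M. G. Crandall, L. C. Evans and R. F. Gariepy, Optimal Lipschitz extensions and the infinity Laplacian, \textit{Calc. Var. Partial Differential Equations} 13 (2001).

\bibitem{De} F. Demengel, Lipschitz interior regularity for the viscosity and weak solutions of the pseudo $p$-Laplacian equation, \textit{Adv. Differential Equations} 21 (2016).

\bibitem{DS} D. De Silva and O. Savin, Global solutions to nonlinear two-phase free boundary problems, \textit{Comm. Pure Appl. Math.} 72 (2019).

\bibitem{GJS} D. Giovagnoli, D. Jesus and L. Silvestre, $C^{1+\alpha}$ regularity for fractional $p$-harmonic functions, arXiv:2509.26565.

\bibitem{Gi} E. Giusti, \textit{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{Ha} R. Hatchi, Wardrop equilibria: long-term variant, degenerate anisotropic PDEs and numerical approximations, arXiv:1507.01400.

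\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \textit{J. Differential Equations} 83 (1990).

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov and N. N. Ural'ceva, \textit{Linear and Quasi-linear Equations of Parabolic Type}, American Mathematical Society, 1968.

\bibitem{LR} P. Lindqvist and D. Ricciotti, Regularity for an anisotropic equation in the plane, \textit{Nonlinear Anal.} 177 (2018).

\bibitem{LRo} T. Lindvall and L. C. G. Rogers, Coupling of multidimensional diffusions by reflection, \textit{Ann. Probab.} 14 (1986).

\bibitem{Ll} B. Lledos, Regularity of the stress field for degenerate and/or singular elliptic problems, preprint.

\bibitem{Mo} C. Mooney, Minimizers of convex functionals with small degeneracy set, \textit{Calc. Var. Partial Differential Equations} 59 (2020).

\bibitem{Mos} J. Moser, A Harnack inequality for parabolic differential equations, \textit{Comm. Pure Appl. Math.} 17 (1964).

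\bibitem{SV} F. Santambrogio and V. Vespri, Continuity in two dimensions for a very degenerate elliptic equation, \textit{Nonlinear Anal.} 73 (2010).

\bibitem{P1} $C^{1,\alpha}$-regularity of the planar orthotropic $p$-Laplacian equation, arXiv:2612.16748.

\bibitem{P2} Sharp gradient regularity for planar orthotropic $p$-harmonic functions, arXiv:2612.15237.

\end{thebibliography}

\end{document}
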